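\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\cX{\mathcal X}
\newcommand\cU{\mathcal U}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\gS{\mathfrak S}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\ur{u_{\rm ref}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Meissner effect in BCS theory]{Meissner effect and London equation for the Bogoliubov--de Gennes model with weak charges and strong fields}
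\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the BCS theory of superconductivity at zero temperature in $\R^3$, coupled to the magnetic field generated by the electrons. The state of the system is an infinite-rank projection solving the Bogoliubov--de Gennes equation together with Amp\`ere's law. We construct solutions when the charge $\eps$ of the particles is small and the external current is strong enough to induce a superflow of order one. Their magnetic field decays exponentially away from the source, on the length scale $1/\eps$. This is the Meissner effect. After rescaling, the field converges at the rate $\eps^2$ to the solution of a London equation involving the full electronic density. The solutions are linearly stable and locally unique up to gauge. The result holds up to the velocity at which a uniform superflow loses its linear stability, and we prove that this velocity is positive.
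\end{abstract}

\maketitle

\section*{Introduction}

In the theory of Bardeen, Cooper and Schrieffer (BCS) \cite{BCS}, the excitations of a superconductor are described by the Bogoliubov--de Gennes operator
$$H=\begin{pmatrix}(p+A)^2-\mu&\Delta\\ \Delta^*&-(p-A)^2+\mu\end{pmatrix}$$
on $L^2(\R^3,\C^2)$. Here $p=-i\nabla$, $\mu>0$ is the chemical potential, and $A$ is the vector potential multiplied by the charge. The \emph{pairing field} $\Delta$ is an operator with a symmetric kernel. Our units are such that $\hbar=2m=1$. At zero temperature, the negative spectral subspace of $H$ is filled. The resulting medium can be polarized by an external field, much like Dirac's vacuum, with the superconducting gap in the role of the mass.

The most characteristic property of this medium is the \emph{Meissner effect}: the induced currents cancel an applied magnetic field, except in a layer whose width is called the penetration depth. F.~and H.~London \cite{London} accounted for it by postulating that the current is proportional to $A$. In \cite{BCS}, such a relation was obtained from linear response with $\Delta$ held fixed, an approximation which breaks gauge invariance. Anderson \cite{Anderson} and Nambu \cite{Nambu} repaired this by including the response of $\Delta$. Nonlinear relations for slowly varying fields were given by Bardeen \cite{Bardeen} and Werthamer \cite{Werthamer}. These arguments are formal.

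On the mathematical side, the translation-invariant BCS model is well understood \cite{HHSS,FHNS,HS08}; see \cite{HS16} for a review. Ginzburg--Landau theory was derived from it by Frank, Hainzl, Seiringer and Solovej \cite{FHSS}, and for fields with non-zero flux by Deuchert, Hainzl and Maier \cite{DHM}. These works concern temperatures close to the critical one. Their magnetic field is weak and \emph{prescribed}, so that it cannot be screened. Chenn and Sigal \cite{CS} included the self-generated field, and constructed normal states and vortex lattices. Bru and de Siqueira Pedra \cite{BP} studied thermodynamic aspects of the Meissner effect in a strong-coupling model with pairing of infinite range. Meissner states have also been much studied within Ginzburg--Landau theory, see for instance \cite{BBC,BatesPan}. To our knowledge, the Meissner effect and London's equation have not been derived from the nonlinear Bogoliubov--de Gennes equations, even for weak fields.

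In this paper we give such a derivation at zero temperature. We place an external current $J(\eps x)$ in an infinite superconductor, where $\eps$ is the charge of the particles. Amp\`ere's law reads
$$\eps^{-2}\curl\curl A+j=J(\eps x),$$
where $j$ is the particle current of the state. We let $\eps\to0$ with $J$ fixed. The potential $A$ is then of order one in a region of size $1/\eps$. We show (Theorem \ref{thm:main}) that the coupled equations have a solution with $A(x)\simeq a(\eps x)$, where
\begin{equation}\label{eq:London}
\curl\curl a+2\rho(\mu-|a|^2)\,a=J
\end{equation}
and $\rho(\mu)$ is the density of the homogeneous BCS state. Both $a$ and the error decay exponentially. We do not assume that $a$ is small, only that $|a|$ stays below the critical value $a_c$ at which a uniform flow stops being linearly stable. That $a_c>0$ (Theorem \ref{thm:stab}) is a form of the Anderson--Higgs mechanism.

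Our method comes from the work of Sabin \cite{Sabin} on Dirac's vacuum with weak interactions and strong external fields, which builds on \cite{HLS}. In that regime the polarization does not disappear with the coupling constant, and the operator with the bare external field is a poor starting point. Sabin's idea is to put the \emph{screened} field and an explicit corrector into a reference operator, to prove that this operator has a gap, and to run the fixed-point argument around it. We follow the same plan. The screened field is now the solution of \eqref{eq:London}, and the corrector is an imaginary contribution to $\Delta$.

Two difficulties are new here. The linearized equation is not a small perturbation of the identity, and gauge invariance gives it an infinite-dimensional kernel. We treat the first by freezing coefficients, in the spirit of the work of E and Lu on deformed crystals \cite{ELu}. For the second we use the background gauge familiar from the stability theory of vortices \cite{GS}.

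Section 1 describes the model and states the results, which are proved in Section 2. Appendix \ref{app} collects the facts we need about the homogeneous gap equation.

\section{Main Results}

\subsection{The BCS model with a self-generated field}

We fix $\mu>0$ and a pair interaction $V=-w^2\not\equiv0$. We assume that $w$ is real, continuous, radial and supported in $\{|r|\le r_0\}$, and that
$$\widehat V(p):=\int_{\R^3}V(r)e^{-ip\cdot r}\,dr\le0 .$$
The strength of $V$ is arbitrary. A negative multiple of the convolution square of the indicator function of a ball is an example.

A state is a projection $\Gamma$ on $L^2(\R^3,\C^2)$ with first row $(\gamma,\alpha)$, where $\gamma$ is the one-body density matrix and $\alpha$ is the pair wave function. The BCS energy \cite{HS16}, with the magnetic energy added, is formally
$$\tr\big((p+A)^2-\mu\big)\gamma+\iint V(x-y)|\alpha(x,y)|^2+\frac1{2\eps^2}\int|\curl A|^2-\int J(\eps x)\cdot A .$$
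Throughout, $J\in C_c^\infty(\R^3,\R^3)$ satisfies $\dv J=0$.

We write the Euler--Lagrange equations in terms of $u=(A,\phi)$. Here $A$ is a real vector field, and $\phi(x,y)=\phi(y,x)$ is a complex function supported in $\{|x-y|\le r_0\}$. We also view $\phi$ as a function of $z=(x+y)/2$ and $r=x-y$. Let $H(u)$ be the operator of the introduction, with $\Delta(x,y)=2w(x-y)\phi(x,y)$. The equations are
\begin{equation}\label{eq:scf}
\left\{\begin{array}{l}
\Gamma=\chi_{(-\infty,0)}(H(u)),\qquad \phi=-w\alpha,\\[2pt]
\eps^{-2}\curl\curl A+j=J(\eps x),\qquad j(x):=2\re\,[(p+A)\gamma](x,x).
\end{array}\right.
\end{equation}
In particular $\Delta=2V\alpha$.

Let $\cX$ be the real Hilbert space of the $u$ with $A\in H^1(\R^3)$ and $\phi\in L^2(\R^6)$. We write $\langle\cdot,\cdot\rangle$ for the real $L^2$ pairing, and $\cX^*$ for the corresponding dual space. For $m\in\Z^3$ we set
$$\|u\|_m^2:=\|A\|^2_{H^1(B(m,2))}+\iint_{|z-m|<2}|\phi|^2,$$
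and we denote by $\cX^\infty$ the space with norm $\sup_m\|u\|_m$. A function $f$ on $\R^3$ acts by $fu:=(f(x)A,f(z)\phi)$.

For $u\in\cX^\infty$, the diagonal entries of $H(u)$ are defined by quadratic forms on $H^1$, and $\Delta$ is bounded. When $0\notin\sigma(H(u))$, we define
$$\Phi(u):=\big(j,\,2(\phi+w\alpha)\big),\qquad \cF_\eps(u):=\Phi(u)+\big(\eps^{-2}\curl\curl A-J(\eps x),\,0\big),$$
with $j$ and $\alpha$ computed from $\Gamma=\chi_{(-\infty,0)}(H(u))$. Proposition \ref{prop:local} below shows that $\Phi$ is well defined and differentiable, and that $\Phi'(u)$ is bounded from $\cX$ to $\cX^*$. The system \eqref{eq:scf} is the equation $\cF_\eps(u)=0$. Formally, $\cF_\eps'$ is the Hessian of the energy once $\Gamma$ has been eliminated.

The equations are invariant under the gauge transformations
$$u^\theta:=\big(A+\nabla\theta,\ e^{-i(\theta(x)+\theta(y))}\phi\big).$$
Their generator and its formal adjoint are
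$$T_u\theta=\big(\nabla\theta,\,-i(\theta(x)+\theta(y))\phi\big),\qquad T_u^*(B,\psi)=-\dv B-2\int\im(\overline\phi\psi)(\cdot,y)\,dy .$$

\subsection{Uniform superflows}\label{sec:flows}

For $A=0$ and a translation-invariant state, the first line of \eqref{eq:scf} is the gap equation
\begin{equation}\label{eq:gap}
\Delta=2V\alpha,\qquad\widehat\alpha=-\frac{\widehat\Delta}{2E},\qquad E(p):=\sqrt{\xi(p)^2+\widehat\Delta(p)^2},\qquad\xi(p):=p^2-\mu .
\end{equation}
For every $\mu>0$ it has a unique solution with $\widehat\Delta>0$, by Lemma \ref{lem:gap}. We denote the corresponding functions by $\alpha_\mu$ and $E_\mu$, and the density by
$$\rho(\mu):=\frac1{2(2\pi)^3}\int_{\R^3}\Big(1-\frac{p^2-\mu}{E_\mu(p)}\Big)dp>0 .$$

For a constant vector $a$ with $|a|^2<\mu$, let
$$\phi_a(r):=-w(r)\,\alpha_{\mu-|a|^2}(r),\qquad u_a:=(a,\phi_a).$$
The operator $H(u_a)$ is the sum of the scalar operator $2a\cdot p$ and of the field-free operator with chemical potential $\mu-|a|^2$. Suppose that
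\begin{equation}\label{eq:Landau}
2|a||p|<E_{\mu-|a|^2}(p)\qquad\text{for all }p\in\R^3 .
\end{equation}
Then $H(u_a)$ has a gap, and the term $2a\cdot p$ does not change its negative spectral projection. Hence
\begin{equation}\label{eq:uniform}
\Phi(u_a)=(j_0(a),0),\qquad j_0(a):=2\rho(\mu-|a|^2)\,a .
\end{equation}

We say that $a$ is \emph{stable} if $|a|^2<\mu$, if \eqref{eq:Landau} holds, and if there are $N,c>0$ such that
\begin{equation}\label{eq:stable}
N\|\curl B\|_{L^2}^2+\langle\Phi'(u_a)v,v\rangle+\|T_{u_a}^*v\|_{L^2}^2\ge c\|v\|_\cX^2\qquad\forall v=(B,\psi)\in\cX .
\end{equation}
In words, for small charges the Hessian of the uniform flow is strictly positive apart from the gauge directions. This is Landau's criterion for the present model. We define
$$a_c:=\sup\{s\ge0:\text{ every }a\text{ with }|a|<s\text{ is stable}\}.$$

\subsection{Statement of the Results}

Our first result says that the condensate can carry a current.

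\begin{theorem}[Stability of slow superflows]\label{thm:stab}
The set of stable vectors is open and contains $0$, so that $a_c>0$. The constants in \eqref{eq:stable} can be chosen uniformly on compact subsets of this set.
\end{theorem}

The second result is the main one. We use the macroscopic variable $X=\eps x$ and write $A^\eps(X):=A(X/\eps)$ and $\phi^\eps(X,r):=\phi(X/\eps,r)$.

\begin{theorem}[Derivation of the London equation]\label{thm:main}
Let $a\in C^2(\R^3,\R^3)$ be a solution of \eqref{eq:London} such that, for some $\kappa_1>0$,
\begin{equation}\label{eq:hyp}
\sup_X|a(X)|<a_c,\qquad \sup_X\,e^{\kappa_1|X|}\big(|a|+|\nabla a|+|\nabla^2a|\big)(X)<\infty .
\end{equation}
Then there are $\eps_0,\kappa,\delta,c,C>0$ such that, for all $0<\eps\le\eps_0$, the system \eqref{eq:scf} has a solution $u=(A,\phi)\in\cX^\infty$ with $\|H(u)^{-1}\|\le C$ and
\begin{equation}\label{eq:main}
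\boxed{\ \big\|e^{\kappa|X|}(A^\eps-a)\big\|_{L^2(\R^3)}+\big\|e^{\kappa|X|}\curl(A^\eps-a)\big\|_{L^2(\R^3)}\le C\eps^2,\ }
\end{equation}
\begin{equation}\label{eq:mainphi}
\big\|e^{\kappa|X|}\big(\phi^\eps(X,r)-\phi_{a(X)}(r)\big)\big\|_{L^2(\R^6)}\le C\eps .
\end{equation}
Every solution $u'$ with $\|u'-u\|_\cX\le\delta$ is of the form $u^\theta$ with $\theta\in H^2(\R^3)$. Finally, with $u^0:=(a(\eps x),\phi_{a(\eps z)}(r))$, we have
\begin{equation}\label{eq:linstab}
\langle\cF_\eps'(u)v,v\rangle\ge c\|v\|_\cX^2\qquad\text{for all $v\in\cX$ such that }T^*_{u^0}v=0 .
\end{equation}
\end{theorem}

The next statement gives conditions on $J$ alone. It involves the critical current
$$j_c:=\sup_{0<s<a_c}2s\,\rho(\mu-s^2)>0 .$$

\begin{corollary}[Meissner effect]\label{cor}
Assume one of the following.
\begin{enumerate}
\item $J=tJ_0$, where $J_0\in C_c^\infty$ is an arbitrary divergence-free field and $|t|\le t_0(J_0,\mu,V)$.
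\item $J$ is a coil, that is $J=f(\varrho,X_3)e_\vartheta$ in cylindrical coordinates, and $\|J\|_{L^\infty}<j_c$.
\end{enumerate}
Then \eqref{eq:London} has a solution satisfying \eqref{eq:hyp}. Consequently, for all small $\eps$, the system \eqref{eq:scf} has a solution such that
$$\boxed{\ \int_{\R^3}e^{2\kappa|X|}\,|\curl A^\eps(X)|^2\,dX\le C,\ }$$
where $\kappa>0$ and $C$ do not depend on $\eps$.
\end{corollary}

\begin{remark}
Without the superconductor, the field of a coil with non-zero magnetic moment decays only like $|X|^{-3}$. In case (2) there is no restriction on the size of the coil. The bare vector potential can therefore be arbitrarily large, while the screened one stays below $a_c$.
\end{remark}

\begin{remark}
Up to a relative correction of order $|a|^2$, Equation \eqref{eq:London} is the linear equation of \cite{London}, with penetration depth $\eps^{-1}(2\rho(\mu))^{-1/2}$ in microscopic units. All the electrons contribute to it, however weak the attraction $V$ is. The shift $\mu-|a|^2$ is Bernoulli's law.
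\end{remark}

\begin{remark}
Our results concern zero temperature and an infinite sample. As is usual for the BCS functional, the direct and exchange terms are omitted. We do not compute $a_c$. Nor do we claim that the solutions are global minimizers: in fields of this strength one expects vortices to lower the energy, the Meissner state being metastable.
\end{remark}

\section{Proofs}

\subsection{Estimates on $\Phi$}

For $M\ge1$, let $\cU_M$ be the set of $u\in\cX^\infty$ with $\|u\|_{\cX^\infty}\le M$ and $\|H(u)^{-1}\|\le M$. For a number $\kappa_0>0$ and $n\in\Z^3$, we define
$$|v|_n:=\sup_me^{-\kappa_0|m-n|}\|v\|_m,\qquad |f|_n^*:=\sup\langle f,v\rangle .$$
The last supremum is over the $v$ with $\|v\|_\cX\le1$ which are supported in $B(n,1)$, in the variables $x$ and $z$ respectively. The following proposition expresses that the response of a gapped state is local.

\begin{proposition}\label{prop:local}
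There are $\kappa_0,\delta_0,C>0$, depending only on $M,\mu,w$, such that for all $u,\tilde u\in\cU_M$, $v\in\cX^\infty$ and $n\in\Z^3$,
\begin{align}
|\Phi'(u)v|_n^*&\le C|v|_n,\label{eq:L1}\\
|(\Phi'(u)-\Phi'(\tilde u))v|_n^*&\le C|u-\tilde u|_n|v|_n,\label{eq:L2}\\
|\Phi(u)-\Phi(\tilde u)-\Phi'(\tilde u)(u-\tilde u)|_n^*&\le C|u-\tilde u|_n^2 .\label{eq:L3}
\end{align}
Moreover, $u+v\in\cU_{2M}$ whenever $\|v\|_{\cX^\infty}\le\delta_0$, and $\langle p\rangle\chi\gamma\chi\langle p\rangle$ is trace class for every $\chi\in C_c^\infty$.
\end{proposition}

It is important that $u-\tilde u$ need not be small in these estimates.

\begin{proof}
\emph{Step 1: resolvent bounds.} Let $h_A=(p+A)^2-\mu$. By Sobolev's inequality on unit cubes, there is $M_0$ such that $(1+p^2)/2\le h_{\pm A}+M_0\le C(1+p^2)$ on $\cU_M$. We write $H=H_++W$, with
$$H_+=\begin{pmatrix}h_A+M_0&0\\0&-h_{-A}-M_0\end{pmatrix},\qquad W=D-M_0\sigma_3,\qquad D=\begin{pmatrix}0&\Delta\\\Delta^*&0\end{pmatrix},$$
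where the $\sigma_i$ are the Pauli matrices. For $\omega\in\R$, we set
$$R=(H-i\omega)^{-1},\qquad G=(H_+-i\omega)^{-1},\qquad S=(1+p^2+|\omega|)^{-1/2}.$$
The form bounds give $\|S^{-1}GS^{-1}\|\le C$. The same bound holds for $R=G-GWG+GWRWG$, since $W$ and $R$ are bounded.

By Sobolev's inequality again, $\|S(H(u+v)-H(u))S\|\le C\|v\|_{\cX^\infty}$ for $\|v\|_{\cX^\infty}\le1$. A Neumann series at $\omega=0$ then proves the assertion on $\cU_{2M}$.

Let $\eta(x)=e^{-\kappa_0\langle x-n\rangle}$. For $0\le k\le4$ we have $\|S(\eta^kH\eta^{-k}-H)S\|\le C\kappa_0$, and likewise for $H_+$. For $\kappa_0$ small, the argument of Combes and Thomas \cite{CT} gives
\begin{equation}\label{eq:CT}
\|S^{-1}\eta^kR\eta^{-k}S^{-1}\|+\|S^{-1}\eta^kG\eta^{-k}S^{-1}\|\le C .
\end{equation}

\emph{Step 2: increments.} Let $F$ be a function of $u$. We call \emph{increments} of $F$ the following quantities, and we give each one a degree $d$ and a size $t$:
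$$\begin{array}{lll}
F(u)\text{ or }F(\tilde u)&d=0,&t=1,\\
F'(u)v\text{ or }F'(\tilde u)v&d=1,&t=|v|_n,\\
F(u)-F(\tilde u)&d=1,&t=|u-\tilde u|_n,\\
(F'(u)-F'(\tilde u))v&d=2,&t=|u-\tilde u|_n|v|_n,\\
F(u)-F(\tilde u)-F'(\tilde u)(u-\tilde u)&d=2,&t=|u-\tilde u|_n^2 .
\end{array}$$
By the Leibniz rule, an increment of a product is a finite sum of products of increments, whose degrees add up and whose sizes multiply.

Since $\|\eta v\|_{\cX^\infty}\le C|v|_n$, an increment $F$ of $H$ or $H_+$ with $d\ge1$ satisfies $\|S\eta^{k+d}F\eta^{-k}S\|\le Ct$. Here and below, all exponents of $\eta$ are at most $4$ in modulus, and $k\ge0$. Writing a tilde for quantities evaluated at $\tilde u$, we have the exact identities $R'v=-R(H'v)R$, $R-\tilde R=-R(H-\tilde H)\tilde R$ and
$$R-\tilde R-\tilde R'(u-\tilde u)=-\tilde R\big(H-\tilde H-\tilde H'(u-\tilde u)\big)\tilde R-(R-\tilde R)(H-\tilde H)\tilde R .$$
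Together with \eqref{eq:CT}, they show that every increment $F$ of $R$ or $G$ satisfies
\begin{equation}\label{eq:incR}
\|S^{-1}\eta^{k+d}F\eta^{-k}S^{-1}\|\le Ct .
\end{equation}
The kernel of $D$ has finite range and is uniformly locally square integrable. Hence its increments satisfy
\begin{equation}\label{eq:incD}
\|\eta^{k+d}F\eta^{-k}\|+\|\eta^{k+d+1}F\eta^{-k}\|_{\gS_2}\le Ct ,
\end{equation}
where $\gS_q$ denotes the Schatten class. The bound on the operator norm also holds for the increments of $W$.

\emph{Step 3: the projection.} Let $Q:=\Gamma-{\rm diag}(0,1)=-\frac1{2\pi}\int_\R(R-G)\,d\omega$. We have
$$R-G=-GDR+M_0\sigma_3G^2-M_0\sigma_3G^2WR,$$
and $\int G^2d\omega=0$. Therefore
\begin{equation}\label{eq:Q}
Q=\frac1{2\pi}\int_\R\big(GDR+M_0\sigma_3G^2WR\big)\,d\omega .
\end{equation}
Take an increment of the integrand, of degree $d\le2$ and size $t$. We multiply it on the left by $\langle p\rangle\eta^4$ and move the weight to the right. By \eqref{eq:incR} and \eqref{eq:incD}, the increments of the factors absorb $d$ powers of $\eta$ in total. At least two powers are left.

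In the term $GDR$, we use one of them to make the middle factor Hilbert--Schmidt. Since $\|\langle p\rangle S\|\le1$ and $\|S\|\le C\langle\omega\rangle^{-1/2}$, the $\gS_2$ norm of this term is at most $Ct\langle\omega\rangle^{-3/2}$.

In the term $G^2WR$, we place one power on each side of the second factor. That factor then has the form $\eta S\,Y\,S\eta$ with $Y$ bounded. The Kato--Seiler--Simon inequality \cite[Theorem 4.1]{Simon} gives $\|\eta S\|_{\gS_4}\le C\langle\omega\rangle^{-1/8}$. The $\gS_2$ norm of this term is thus at most $Ct\langle\omega\rangle^{-1/2-1/4-1}$.

Both bounds are integrable in $\omega$. Hence every increment $F$ of $Q$ satisfies
\begin{equation}\label{eq:incQ}
\|\langle p\rangle\eta^4F\|_{\gS_2}\le Ct .
\end{equation}
This controls the kernel $F(x,y)$ in $H^1(B(n,r_0+2);L^2(dy))$.

\emph{Step 4: conclusion.} The first row of $Q$ is $Y=(\gamma,\alpha)$, and $\Gamma^2=\Gamma$ gives $\gamma=YY^*$. This proves the trace-class statement, as well as the formula
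$$j(x)=2\re\int_{\R^3}\overline{Y(x,y)}\cdot(-i\nabla_x+A(x))Y(x,y)\,dy .$$
Because $H^1\subset L^6$ locally, the right side is a sum of bounded multilinear maps of $A$ and $Y$, with values in $L^{3/2}(B(n,1))\subset H^{-1}(B(n,1))$. The second component of $\Phi$ is linear in $(\phi,Y)$. The Leibniz rule and \eqref{eq:incQ} now give \eqref{eq:L1}--\eqref{eq:L3}.
\end{proof}

By \eqref{eq:L1}, $\Phi'(u)$ extends by continuity to fields $v$ of polynomial growth. Let $(\zeta_n)_{n\in\Z^3}$ be a smooth periodic partition of unity subordinate to the balls $B(n,1)$. Then \eqref{eq:L1} implies
\begin{equation}\label{eq:kernel}
|\langle\Phi'(u)\zeta_mv,\zeta_nv'\rangle|\le Ce^{-\kappa_0|m-n|}\|v\|_m\|v'\|_n .
\end{equation}
For every smooth $g$ with $|\nabla g|\le\kappa_0/2$, we also have
\begin{equation}\label{eq:sum}
\|e^gf\|_{\cX^*}^2\le C\sum_ne^{2g(n)}(|f|^*_n)^2,\qquad\sum_ne^{2g(n)}|v|_n^2\le C\|e^gv\|_\cX^2 .
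\end{equation}
In particular, $\Phi'(u):\cX\to\cX^*$ is bounded, and it depends on $u\in\cU_M$ in a Lipschitz way for the norm of $\cX^\infty$.

\begin{lemma}[Gauge invariance]\label{lem:gauge}
For $u\in\cU_M$ and real $\theta\in C_c^\infty$, we have
\begin{equation}\label{eq:Noether}
\langle\Phi(u),T_u\theta\rangle=0\qquad\text{and}\qquad\langle\cF_\eps(u),T_u\theta\rangle=0 .
\end{equation}
If $a$ satisfies \eqref{eq:Landau}, then the quadratic form $\langle\Phi'(u_a)v,v\rangle$ is invariant under $v\mapsto v+T_{u_a}\theta$, for all $\theta\in H^2$.
\end{lemma}

\begin{proof}
The kernel of $\alpha$ is symmetric, because $U\overline HU^{-1}=-H$ for $U=i\sigma_2$. The upper left block of the identity $[H,\Gamma]=0$ is
$$[h_A,\gamma]=\alpha\Delta^*-\Delta\alpha^* .$$
We multiply by $\theta$ and take the trace, with a momentum cut-off which is then removed. This is legitimate because $h_A$ is local and $\gamma$ is locally trace class from $H^{-1}$ to $H^1$. Since $[\theta,h_A]=i\{p+A,\nabla\theta\}$, we obtain
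$$\int j\cdot\nabla\theta=-\im\iint(\theta(x)+\theta(y))\,\overline\alpha\,\Delta .$$
This is the first identity in \eqref{eq:Noether}. The second follows from $\curl\nabla\theta=0$ and $\dv J=0$.

Now differentiate the first identity at $u_a$. As the second component of $\Phi(u_a)$ vanishes, we get $\langle\Phi'(u_a)v,T_{u_a}\theta\rangle=0$. On the other hand, $H(u_a^\theta)$ is the conjugate of $H(u_a)$ by $e^{-i\theta\sigma_3}$. Hence $\Phi(u_a^\theta)=\Phi(u_a)$ and $\Phi'(u_a)T_{u_a}\theta=0$. Both facts extend to $\theta\in H^2$ by density.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}

Condition \eqref{eq:Landau} is open, and it holds at $a=0$. By Lemma \ref{lem:gap} and \eqref{eq:L2}, the forms in \eqref{eq:stable} are norm continuous in $a$. This proves the openness and the local uniformity. It remains to show that $a=0$ is stable.

The three forms in \eqref{eq:stable} are translation invariant. They are diagonalized by the Fourier transform in $x$ for $B$ and in $z$ for $\psi$, whose variable we call $q$. The symbol of $\Phi'(u_0)$ is obtained by applying this operator to plane waves. By \eqref{eq:L1}, it is norm continuous at $q=0$. We treat low and high frequencies separately.

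\subsubsection{The response of the pairing field}

Let ${\bf n}(p)=(\xi\sigma_3+\widehat\Delta\sigma_1)/E$. In momentum space, the first-order variation of $\Gamma$ is
$$\delta\Gamma(p,p')=-\frac{\delta H(p,p')-{\bf n}(p)\,\delta H(p,p')\,{\bf n}(p')}{2(E(p)+E(p'))} .$$
Take $v=(0,\psi_1+i\psi_2)$ with $\psi_1,\psi_2$ real, so that $\delta H=2w\psi_1\sigma_1-2w\psi_2\sigma_2$. Reading off the components of $\delta\Gamma$ along $\sigma_1$ and $\sigma_2$, we find that the second component of $\Phi'(u_0)v$ is
$$2(1-w\Pi_1w)\psi_1+2i(1-w\Pi_2w)\psi_2 .$$
Here $\Pi_1$ and $\Pi_2$ are the multipliers
$$\Pi_1=\frac1{E+E'}\Big(1+\frac{\xi\xi'-\widehat\Delta\widehat\Delta'}{EE'}\Big),\qquad\Pi_2=\frac1{E+E'}\Big(1+\frac{\xi\xi'+\widehat\Delta\widehat\Delta'}{EE'}\Big).$$
Unprimed functions are evaluated at $k+q/2$ and primed ones at $k-q/2$, where $k$ is dual to $r$. By the Cauchy--Schwarz inequality,
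$$\Pi_1,\ \Pi_2\le\frac2{E+E'}\le\frac12\Big(\frac1E+\frac1{E'}\Big).$$

Let $\cK=wE^{-1}w$ and $f=\phi_0/\|\phi_0\|_{L^2}$. By Lemma \ref{lem:gap}, we have $1-\cK\ge c_0(1-|f\rangle\langle f|)$ for some $c_0>0$. The operators $wE(k\pm q/2)^{-1}w$ are the conjugates of $\cK$ by $e^{\mp iq\cdot r/2}$. The sum of the projections on two unit vectors has norm one plus the modulus of their scalar product. Hence, at frequency $q$,
\begin{equation}\label{eq:Goldstone}
1-w\Pi_iw\ge\frac{c_0}2\Big(1-\Big|\int f(r)^2e^{iq\cdot r}dr\Big|\Big),\qquad i=1,2 .
\end{equation}
For every $q_0>0$, the right side has a positive infimum over $|q|\ge q_0$.

\subsubsection{Low frequencies}

At $q=0$ we have $\Pi_1=\xi^2/E^3$ and $\Pi_2=1/E$. A constant $B=b$ does not change $\Gamma$ to first order, so that $\Phi'(u_0)(b,0)=(2\rho(\mu)b,0)$. A perturbation $\psi$ which depends only on $r$ creates no current, since $\widehat\gamma$ remains even. The symbol of the left side of \eqref{eq:stable} at $q=0$ is therefore
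$$2\rho(\mu)|b|^2+2\langle\psi_1,(1-w\xi^2E^{-3}w)\psi_1\rangle+2\langle\psi_2,(1-\cK)\psi_2\rangle+4|\langle\phi_0,\psi_2\rangle|^2 .$$
By Lemma \ref{lem:gap}, it is bounded below by $c(|b|^2+\|\psi\|^2)$. By continuity, there is $q_0>0$ such that \eqref{eq:stable} holds, for any $N\ge0$, on fields with frequencies $|q|\le q_0$.

\subsubsection{High frequencies}

Let $v=(B,\psi)$ have frequencies $|q|\ge q_0$. We decompose $B=B_\perp+\nabla\theta$, with $\dv B_\perp=0$ and $\theta\in H^2$. Then $v=(B_\perp,\psi')+T_{u_0}\theta$ for some $\psi'$. By Lemma \ref{lem:gauge}, \eqref{eq:Goldstone} and the boundedness of $\Phi'(u_0)$,
$$\langle\Phi'(u_0)v,v\rangle\ge c\|\psi'\|_{L^2}^2-C\|B_\perp\|_{H^1}^2 .$$
Since $\|\curl B\|_{L^2}\ge c\|B_\perp\|_{H^1}$, the first two terms of \eqref{eq:stable} control $\|(B_\perp,\psi')\|_\cX^2$ when $N$ is large. Finally, $T_{u_0}^*T_{u_0}$ is a Fourier multiplier bounded below by $q^2$. Thus
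$$\|\theta\|_{H^2}\le C\|T^*_{u_0}T_{u_0}\theta\|_{L^2}\le C\|T_{u_0}^*v\|_{L^2}+C\|\psi'\|_{L^2},$$
and \eqref{eq:stable} follows. \qed

\subsection{Proof of Theorem \ref{thm:main}}

From now on, constants may depend on the function $a$, but not on $\eps$, which is assumed small. The values of $a$ lie in a compact set of stable vectors. The reference operator is $H(\ur)$, where
\begin{equation}\label{eq:ref}
\boxed{\ \ur:=\Big(a(\eps x),\ \phi_{a(\eps z)}(r)+i\eps\,\phi^{(1)}(\eps z,r)\Big)\ }
\end{equation}
and the corrector $\phi^{(1)}$ is defined in \eqref{eq:corr} below.

\begin{remark}
The bare potential, which solves $\curl\curl a=J$, cannot be used in \eqref{eq:ref}: the current $j$ that it leaves out is as large as $J$. The corrector is needed too. The perturbed region has volume $\eps^{-3}$, so that a local error of order $\eps$ has a norm of order $\eps^{-1/2}$. The corrector brings this down to $\eps^{1/2}$.
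\end{remark}

\subsubsection{The corrector}

Let $b\in\R^3$ be stable and let ${\bf m}$ be a $3\times3$ matrix. We consider the linearly growing field
$$\ell_{b,{\bf m}}:=\big({\bf m}x,\ \partial_b\phi_b\cdot{\bf m}z\big).$$
A translation changes it by a constant field tangent to the family $(u_b)$. The response to such a field is found by differentiating \eqref{eq:uniform}. Hence
$$\Phi'(u_b)\ell_{b,{\bf m}}-\big(j_0'(b){\bf m}x,\,0\big)$$
is translation invariant. It is thus of the form $(j_1,s_1(r))$, with $j_1\in\R^3$ and $s_1$ even and square integrable.

The anti-unitary operator $f(x)\mapsto\overline{f(-x)}$ commutes with $p$. It follows that $\Phi$ commutes with the real-linear involution
$$\Theta(A,\phi):=\big(A(-x),\ \overline{\phi(-x,-y)}\big).$$
We have $\Theta u_b=u_b$ and $\Theta\ell_{b,{\bf m}}=-\ell_{b,{\bf m}}$, so that $(j_1,s_1)$ is odd under $\Theta$. This means that $j_1=0$ and that $s_1$ is purely imaginary:
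\begin{equation}\label{eq:first}
\Phi'(u_b)\ell_{b,{\bf m}}=\big(j_0'(b){\bf m}x,\ i\sigma_{b,{\bf m}}(r)\big).
\end{equation}
The real function $\sigma_{b,{\bf m}}$ is linear in ${\bf m}$. By \eqref{eq:L2}, it is locally Lipschitz in $b$, with values in $L^2$.

Next, let $\psi(r)$ be real and even. Adding $i\psi$ to $\phi_b$ does not change $|\widehat\Delta|$ to first order. The explicit form of a translation-invariant $\Gamma$ then gives
\begin{equation}\label{eq:imag}
\Phi'(u_b)(0,i\psi)=\big(0,\ 2i(1-\cK_b)\psi\big),\qquad\cK_b:=wE_{\mu-|b|^2}^{-1}w .
\end{equation}
By Lemma \ref{lem:gap}, $1-\cK_b$ is invertible on $\phi_b^\perp$, and its inverse is smooth in $b$. We may therefore define $\phi^{(1)}(X,\cdot)\perp\phi_{a(X)}$ and $\lambda(X)\in\R$ by
\begin{equation}\label{eq:corr}
2(1-\cK_{a(X)})\,\phi^{(1)}(X,\cdot)+\sigma_{a(X),\nabla a(X)}=\lambda(X)\,\phi_{a(X)} .
\end{equation}
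These functions do not depend on $\eps$. By \eqref{eq:hyp}, their size and their local Lipschitz constants are $O(e^{-\kappa_1|X|})$, where $\phi^{(1)}(X,\cdot)$ is measured in $L^2$.

\subsubsection{Spectral properties of the reference operator}

We fix a smooth partition $\sum_i\chi_i^2=1$ with bounded overlap, at the scale $\eps^{-1/2}$. Thus $\chi_i$ is supported in a ball of radius $C\eps^{-1/2}$ around a point $x_i$, and $|\nabla^k\chi_i|\le C\eps^{k/2}$. We set $a_i:=a(\eps x_i)$. On any fixed neighborhood of this ball, $\ur-u_{a_i}$ is locally of size $O(\eps^{1/2})$.

\begin{lemma}\label{lem:gapref}
There is $M$ independent of $\eps$ such that $\ur\in\cU_M$.
\end{lemma}

\begin{proof}
By \eqref{eq:Landau} and compactness, $\|H(u_{a_i})f\|_{L^2}\ge c\|f\|_{H^2}$ uniformly in $i$. The operator $H(\ur)$ is self-adjoint on $H^2$, and
$$\|H(u_{a_i})\chi_if-\chi_iH(\ur)f\|_{L^2}\le C\eps^{1/2}\|f\|_{H^2(\Omega_i)},$$
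where $\Omega_i$ is the $r_0$-neighborhood of the support of $\chi_i$. Summing the squares over $i$ gives $\|H(\ur)f\|_{L^2}\ge c'\|f\|_{H^2}$ for small $\eps$.
\end{proof}

We enlarge $M$ so that $\cU_M$ also contains all the $u_{a(X)}$. In what follows, $\kappa_0$ is the constant given by Proposition \ref{prop:local} for $\cU_{2M}$.

\subsubsection{The residual}

\begin{lemma}\label{lem:res}
For all $n\in\Z^3$, we have $|\cF_\eps(\ur)|_n^*\le C\eps^2e^{-\kappa_1\eps|n|}$.
\end{lemma}

\begin{proof}
Let $b=a(\eps n)$, ${\bf m}=\nabla a(\eps n)$ and $t_n=e^{-\kappa_1\eps|n|}$. Let $\ell$ be the field $\ell_{b,{\bf m}}$, translated so as to be centered at $n$. By Taylor's formula and \eqref{eq:hyp},
$$|\ur-u_b|_n\le C\eps t_n,\qquad\big|\ur-u_b-\eps\ell-\eps\big(0,i\phi^{(1)}(\eps n,\cdot)\big)\big|_n\le C\eps^2t_n .$$
Indeed, at distance $s$ from $n$ the remainders grow at most like $(1+s)^2e^{\kappa_1\eps s}$, which is absorbed by the weight $e^{-\kappa_0s}$.

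We apply \eqref{eq:L3} with $\tilde u=u_b$, and then \eqref{eq:L1}. Using \eqref{eq:uniform}, \eqref{eq:first}, \eqref{eq:imag} and \eqref{eq:corr}, we obtain
$$\Phi(\ur)=\big(j_0(b)+\eps j_0'(b){\bf m}(x-n),\ i\eps\lambda(\eps n)\phi_b\big)+O(\eps^2t_n)$$
in the seminorm $|\cdot|_n^*$. On $B(n,1)$, the first component equals $j_0(a(\eps x))$ up to $O(\eps^2t_n)$. The London equation says that $\eps^{-2}\curl\curl[a(\eps x)]-J(\eps x)=-j_0(a(\eps x))$. Hence
\begin{equation}\label{eq:res}
\cF_\eps(\ur)=\big(0,\ i\eps\lambda(\eps z)\phi_{a(\eps z)}\big)+O(\eps^2t_n).
\end{equation}

It remains to see that $\lambda=0$. We apply \eqref{eq:Noether} to $\ur$, with $\theta(x)=\vartheta(\eps x)$ for a fixed $\vartheta\in C_c^\infty$. The field $T_{\ur}\theta$ is supported in $O(\eps^{-3})$ unit cubes. In each of them it equals $(0,-2i\vartheta(\eps z)\phi_{a(\eps z)})+O(\eps)$. By \eqref{eq:res},
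$$0=-2\eps^{-2}\int_{\R^3}\lambda(X)\vartheta(X)\|\phi_{a(X)}\|_{L^2}^2\,dX+O(\eps^{-1}).$$
Since $\lambda$ does not depend on $\eps$ and $\vartheta$ is arbitrary, $\lambda$ vanishes.
\end{proof}

\subsubsection{The linearized operator}

We write $T:=T_{u^0}$, with $u^0$ as in Theorem \ref{thm:main}. Since $\phi_a$ is bounded, $T^*:\cX\to L^2$ is bounded. We define
$$L:=\cF_\eps'(\ur)+TT^*,\qquad\|v\|_\eps^2:=\|v\|_\cX^2+\eps^{-2}\|\curl B\|_{L^2}^2,\qquad g(x):=\kappa\eps\langle x\rangle .$$

\begin{lemma}\label{lem:L}
We have $\langle Lv,v\rangle\ge c\|v\|_\eps^2$ for all $v\in\cX$. Moreover, there is $\kappa_2>0$ independent of $\eps$ such that, for $0\le\kappa\le\kappa_2$,
\begin{equation}\label{eq:inv}
\|e^gL^{-1}f\|_\eps\le C\|e^gf\|_{\cX^*}.
\end{equation}
\end{lemma}

\begin{proof}
The term $\eps^{-2}\|\curl B\|^2$ is too large to be localized at the scale $\eps^{-1/2}$. We therefore localize only the part $N\|\curl B\|^2$ of it, where $N$ is a constant for which \eqref{eq:stable} holds uniformly on the range of $a$. Let
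$$\mathfrak q(v):=N\|\curl B\|_{L^2}^2+\langle\Phi'(\ur)v,v\rangle+\|T^*v\|_{L^2}^2,$$
and let $\mathfrak q_i$ be the left side of \eqref{eq:stable} at the vector $a_i$. We claim that
\begin{equation}\label{eq:IMS}
\Big|\mathfrak q(v)-\sum_i\mathfrak q_i(\chi_iv)\Big|\le C\eps^{1/2}\|v\|_\cX^2 .
\end{equation}

For the first term of $\mathfrak q$, this is the Leibniz rule. For the last one, we note that $\chi_iT^*v-T_{u_{a_i}}^*\chi_iv$ is bounded in $L^2$ by $C\eps^{1/2}$ times the norm of $v$ near the support of $\chi_i$.

For the middle term, we write $v=\sum_m\zeta_mv$ and use the estimates
$$\|(\chi_i-\chi_i(m))\zeta_mv\|_\cX\le C\eps^{1/2}\|v\|_m,\qquad\Big|1-\sum_i\chi_i(m)\chi_i(n)\Big|\le C\eps^{1/2}|m-n| .$$
By \eqref{eq:kernel} and Schur's test, $\langle\Phi'(\ur)v,v\rangle$ differs from $\sum_i\langle\Phi'(\ur)\chi_iv,\chi_iv\rangle$ by $O(\eps^{1/2})\|v\|_\cX^2$. In the $i$-th term of this sum, only points $n$ with $|\ur-u_{a_i}|_n\le C\eps^{1/2}$ contribute. By \eqref{eq:L2}, we may thus replace $\ur$ by $u_{a_i}$ at the same cost. This proves \eqref{eq:IMS}.

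It follows from \eqref{eq:stable} and \eqref{eq:IMS} that $\mathfrak q(v)\ge c\|v\|_\cX^2$ for small $\eps$. As $\eps^{-2}\ge2N$, the first assertion follows.

We now compare $e^gLe^{-g}$ with $L$. The magnetic term of the conjugated form is
$$\eps^{-2}\int(\curl B-\nabla g\times B)\cdot(\curl B'+\nabla g\times B').$$
Since $|\nabla g|\le\kappa\eps$, it differs from the original one by at most $C\kappa\|v\|_\eps\|v'\|_\eps$, for $\kappa\le1$. The operators $e^{\pm g}T^*e^{\mp g}-T^*$ are $O(\eps)$ from $\cX$ to $L^2$. Finally, \eqref{eq:kernel} gives
\begin{multline*}
\big|\langle\Phi'(\ur)e^{-g}\zeta_mv,e^g\zeta_nv'\rangle-\langle\Phi'(\ur)\zeta_mv,\zeta_nv'\rangle\big|\\
\le C\eps(1+|m-n|)e^{-\kappa_0|m-n|/2}\|v\|_m\|v'\|_n ,
\end{multline*}
which sums to $O(\eps)\|v\|_\cX\|v'\|_\cX$. For small $\kappa$ and $\eps$, the form of $e^gLe^{-g}$ is therefore bounded and coercive for $\|\cdot\|_\eps$, with uniform constants. The Lax--Milgram theorem gives \eqref{eq:inv}.
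\end{proof}

\begin{lemma}\label{lem:FP}
There is $\delta_1>0$ such that, if $\|u-u^0\|_{\cX^\infty}\le\delta_1$, then $T^*T_u:H^2\to L^2$ is invertible, with an inverse bounded uniformly in $u$ and $\eps$.
\end{lemma}

\begin{proof}
Let $\phi^0$ be the second component of $u^0$. It is real and bounded, and $\int\phi^0(x,y)^2dy\ge c$ for all $x$. We use the inequalities
$$2\theta(x)^2\le|\theta(x)+\theta(y)|^2+|\theta(x)-\theta(y)|^2,\qquad\iint_{|x-y|\le r_0}|\theta(x)-\theta(y)|^2\le C\|\nabla\theta\|_{L^2}^2 .$$
They give $\|\theta\|_{L^2}\le C\|T\theta\|_{L^2}$. Since $T^*T-p^2$ is bounded on $L^2$, the operator $T^*T:H^2\to L^2$ has a uniformly bounded inverse. By the local embedding $H^2\subset L^\infty$, we have $\|(T_u-T)\theta\|_\cX\le C\|u-u^0\|_{\cX^\infty}\|\theta\|_{H^2}$. The lemma follows by a Neumann series.
\end{proof}

\subsubsection{End of the proof of Theorem \ref{thm:main}}

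We fix $0<\kappa\le\kappa_2$ with $\kappa<\kappa_1$. We first solve the gauge-fixed equation
\begin{equation}\label{eq:fixed}
\cF_\eps(\ur+v)+TT^*v=0 .
\end{equation}
It is equivalent to
$$v=-L^{-1}\big(\cF_\eps(\ur)+\cN(v)\big),\qquad\cN(v):=\Phi(\ur+v)-\Phi(\ur)-\Phi'(\ur)v .$$
By Lemma \ref{lem:res} and \eqref{eq:sum},
$$\|e^g\cF_\eps(\ur)\|^2_{\cX^*}\le C\eps^4\sum_ne^{-2(\kappa_1-\kappa)\eps|n|}\le C\eps .$$
If $v,v'$ are small in $\cX$, then $\ur+v$ and $\ur+v'$ belong to $\cU_{2M}$. The estimates \eqref{eq:L2} and \eqref{eq:L3} give
$$|\cN(v)-\cN(v')|_n^*\le C(|v|_n+|v'|_n)|v-v'|_n,$$
and hence, by \eqref{eq:sum},
\begin{equation}\label{eq:contr}
\|e^g(\cN(v)-\cN(v'))\|_{\cX^*}\le C\big(\|v\|_\cX+\|v'\|_\cX\big)\|e^g(v-v')\|_\cX .
\end{equation}
By \eqref{eq:inv}, the fixed-point map is a contraction of the ball $\{\|e^gv\|_\eps\le C_1\eps^{1/2}\}$ into itself, for $C_1$ large and $\eps$ small. We obtain a solution $v$ of \eqref{eq:fixed} with
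\begin{equation}\label{eq:v}
\|e^gv\|_\eps\le C_1\eps^{1/2}.
\end{equation}

Let $u=\ur+v$ and $\theta_0=T^*v\in L^2$. We show that $\theta_0=0$. By \eqref{eq:fixed}, $\cF_\eps(u)=-T\theta_0$ belongs to $\cX^*$, so that \eqref{eq:Noether} extends to all $\theta\in H^2$. Lemma \ref{lem:FP} provides $\theta\in H^2$ with $T^*T_u\theta=\theta_0$. Then
$$0=\langle\cF_\eps(u),T_u\theta\rangle=-\langle\theta_0,T^*T_u\theta\rangle=-\|\theta_0\|_{L^2}^2 .$$
Thus $\cF_\eps(u)=0$, and $u\in\cU_{2M}$ solves \eqref{eq:scf}.

The change of variables $X=\eps x$ multiplies $L^2$ norms by $\eps^{3/2}$, and turns $\eps^{-1}\curl$ into $\curl$. Therefore \eqref{eq:v} implies \eqref{eq:main}. It also implies \eqref{eq:mainphi}, in which the corrector is the dominant error. The bound \eqref{eq:linstab} follows from Lemma \ref{lem:L}, since $\Phi'(u)-\Phi'(\ur)$ is $O(\eps^{1/2})$ from $\cX$ to $\cX^*$.

Finally, let $u'$ be a solution with $\|u'-u\|_\cX\le\delta$. For small $\eps$ we have $\|u'-\ur\|_\cX\le2\delta$. Consider the map $\theta\mapsto T^*(u'^{\,\theta}-\ur)$ from $H^2$ to $L^2$. Its value at $0$ is $O(\delta)$, its derivative at $0$ is $T^*T_{u'}$, and its second derivative is uniformly bounded on the unit ball. If $\delta$ is small, Lemma \ref{lem:FP} and the inverse function theorem give a zero $\theta$ of norm $O(\delta)$. Then $v'=u'^{\,\theta}-\ur$ solves \eqref{eq:fixed}, and $\|v'\|_\cX\le C\delta$. The estimates \eqref{eq:inv} and \eqref{eq:contr} with $\kappa=0$ yield $\|v-v'\|_\cX\le C\delta\|v-v'\|_\cX$. Hence $v'=v$ for $\delta$ small enough. \qed

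\subsection{Proof of Corollary \ref{cor}}

In view of Theorem \ref{thm:main}, it suffices to solve \eqref{eq:London}.

\subsubsection{Small currents}

Let $m_0=2\rho(\mu)$ and $0<\kappa_1<\sqrt{m_0}$. The operator
$$(\curl\curl+m_0)^{-1}=\big(1-m_0^{-1}\nabla\dv\big)(p^2+m_0)^{-1}$$
is bounded on $\mathcal Y:=e^{-\kappa_1\langle X\rangle}H^4(\R^3)$. The London equation can be written
$$a=(\curl\curl+m_0)^{-1}\Big(tJ_0+2\big(\rho(\mu)-\rho(\mu-|a|^2)\big)a\Big).$$
The space $\mathcal Y$ is an algebra, and the nonlinearity is smooth and vanishes to third order at $0$. For small $t$, the contraction principle gives a solution with $\|a\|_{\mathcal Y}=O(t)$. It satisfies \eqref{eq:hyp}, because $H^4\subset C^2_b$ and $a_c>0$.

\subsubsection{Coils}

We choose $s_*<a_c$ such that $2s_*\rho(\mu-s_*^2)\ge\|J\|_{L^\infty}$. We set
$$\nu(s):=2\rho\big(\mu-\min(s,s_*)^2\big)\ge\nu_0>0,\qquad F(s):=\int_0^s\tau\,\nu(\tau)\,d\tau .$$
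The functional
$$\int_{\R^3}\Big(\frac12|\nabla a|^2+F(|a|)-J\cdot a\Big)$$
is coercive and weakly lower semi-continuous on $H^1$. It has a minimizer among the fields of the form $f(\varrho,X_3)e_\vartheta$. These fields are the fixed points of a compact group of symmetries of the functional. The group is generated by the rotations about the axis and by $a\mapsto-\Sigma a(\Sigma\,\cdot)$, where $\Sigma$ is the reflection in a plane containing the axis. The minimizer is therefore a critical point on all of $H^1$, and
$$p^2a+\nu(|a|)a=J .$$
It is divergence free, so that $p^2a=\curl\curl a$.

By Kato's inequality, $p^2|a|+\nu(|a|)|a|\le|J|$. Testing against $(|a|-s_*)_+$ gives $|a|\le s_*$, and hence $a$ solves \eqref{eq:London}. The same inequality gives $|a|\le(p^2+\nu_0)^{-1}|J|$, which decays exponentially. Interior elliptic estimates show that $a$ is smooth and that its derivatives decay at the same rate. Thus \eqref{eq:hyp} holds. \qed

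\appendix

\section{The homogeneous gap equation}\label{app}

Existence and uniqueness for \eqref{eq:gap} under our assumptions are known, see \cite{HHSS,FHNS,HS08}. We include a proof, together with the non-degeneracy properties used above.

\begin{lemma}\label{lem:gap}
For every $\mu>0$, Equation \eqref{eq:gap} has exactly one bounded solution $\widehat\Delta>0$, and this solution is radial. Let $\phi=-w\alpha_\mu$. The operator $\cK=wE^{-1}w$ is compact, and its largest eigenvalue is $1$. This eigenvalue is simple, with eigenvector $\phi$. Moreover, $1-w\xi^2E^{-3}w\ge c>0$. The maps $\mu\mapsto\phi\in L^\infty$ and $\mu\mapsto\rho(\mu)$ are smooth.
\end{lemma}

\begin{proof}
Since $V$ is continuous and $\widehat V\le0$, we have $\widehat V\in L^1$. The gap equation reads
$$\widehat\Delta=(2\pi)^{-3}\,|\widehat V|*\frac{\widehat\Delta}{\sqrt{\xi^2+\widehat\Delta^2}},$$
and its right side is a bounded, increasing function of $\widehat\Delta\ge0$. Let $\Omega$ be a thin shell around the sphere $p^2=\mu$. Because $\widehat V(0)<0$, the right side evaluated at $t{\bf 1}_\Omega$ is at least $ct\log(1/t)$ on $\Omega$. Hence $t{\bf 1}_\Omega$ is a subsolution for small $t$. Monotone iteration gives a non-zero, bounded, continuous and radial solution. If this solution vanished at one point, it would vanish on a ball of fixed radius around that point, and then everywhere. Thus $\widehat\Delta>0$ and $\inf E>0$. Also $\widehat\alpha\in L^2$, so that $\Delta=2V\alpha\in L^2$ and $\widehat\alpha\in L^1$.

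For any such solution we have $(E+V)\alpha=0$ and $\widehat\alpha<0$. In momentum space, the semigroup of $E+V$ improves positivity. By the Perron--Frobenius theorem, $E+V\ge0$ and the kernel of this operator is spanned by $\alpha$. The Birman--Schwinger principle gives the assertions on $\cK$. The operator
$$1-w\xi^2E^{-3}w=(1-\cK)+w\widehat\Delta^2E^{-3}w$$
is non-negative and injective. It is a compact perturbation of the identity, and is therefore bounded below by some $c>0$.

Suppose that $(\alpha',E')$ is a second solution. The inequalities $\langle\alpha',(E+V)\alpha'\rangle\ge0$ and $\langle\alpha,(E'+V)\alpha\rangle\ge0$ imply
$$\int(E-E')\big(\widehat{\alpha'}^{\,2}-\widehat\alpha^{\,2}\big)\ge0 .$$
But $\widehat\alpha^{\,2}=(1-\xi^2/E^2)/4$ is strictly increasing in $E$ where $\xi\ne0$. Hence $E=E'$, which proves uniqueness.

Finally, the gap equation can be written $\phi=wE^{-1}w\phi$, for $\phi$ real, even and square integrable. This equation is smooth in $(\mu,\phi)$ near a solution, and its linearization in $\phi$ is $1-w\xi^2E^{-3}w$. The implicit function theorem gives a smooth local branch of solutions. Along it, the eigenvalue $1$ of $\cK$ remains the largest one by continuity. Thus $\alpha$ remains a ground state of $E+V$, and $\widehat\Delta$ remains positive. By uniqueness, this branch is the solution constructed above. Smoothness with values in $L^\infty$ follows from the equation, since $E^{-1}\in L^2$. The smoothness of $\rho$ follows from the identity $1-\xi/E=\widehat\Delta^2/(E(E+\xi))$.
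\end{proof}

\end{document}
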